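\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\e}{\epsilon}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\vev}[1]{\langle #1\rangle}

\begin{document}

\title{Multi-Instanton Recursion Relations for Every Simple Gauge Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
I determine the exact contribution of zero-size instantons in pure $N=2$
supersymmetric Yang--Mills theory, for every simple gauge group and every
winding number. From it I derive an explicit recursion among correlators at
different winding numbers. I also prove the four-dimensional
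Nakajima--Yoshioka blowup equations for all these groups, and show that the
instanton series has infinite radius of convergence when $\e_1/\e_2$ is not
real.
\end{abstract}

\section{Introduction}

For the gauge group $SU(N)$, multi-instanton calculus in $N=2$ super
Yang--Mills theory has become an exact tool. An early step was to write
semiclassical correlators as integrals of differential forms over the
instanton moduli space \cite{bftt}. Reviewing that work, Fucito \cite{fucito}
pointed out that these integrals reduce to zero-size instantons, and
suggested that this could relate different winding numbers recursively.
Nekrasov then evaluated the integrals in the $\Omega$-background as sums over
Young diagrams \cite{nek}, and two kinds of recursion emerged. One is the set
of blowup equations of Nakajima and Yoshioka \cite{ny}. The other is modelled
on Zamolodchikov's recursion for conformal blocks \cite{zam}. It was found for
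$SU(2)$ and $SU(3)$ in \cite{pog,fl} and proved for $SU(N)$ by Sysoeva and
Bykov \cite{sb}. The Young diagram sums have also led to convergence theorems
for unitary groups, see \cite{lf} and the references there.

Less is known for other groups. The partition function is well defined
\cite{bfg,brav} and has the Seiberg--Witten limit \cite{be}. For simply laced
groups it is the norm of a Whittaker vector of a $W$-algebra \cite{bfn}. The
blowup equations, however, were derived for a general group in
\cite[\S9]{ny} only under assumptions on the geometry of Uhlenbeck spaces.
They have since been used as a conjecture to count exceptional instantons
\cite{ks,kklls}. As far as I know, there is no recursion of Zamolodchikov type
and no convergence theorem for a general group. The obstacle is that the
proofs for $SU(N)$ use a smooth resolution of the moduli space with explicit
fixed points, while the exceptional groups lack even an ADHM construction.

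In order to do without a resolution, I prove that zero-size instantons split
off from a background instanton as a direct factor of the moduli space,
compatibly with all the torus symmetries. This is statement (A) below. It has
three consequences, each valid for every simple group and every winding
number:
\begin{itemize}
\item[(B)] a formula for all poles and residues of the correlators in the
Coulomb moduli, and a recursion of the kind anticipated in \cite{fucito},
equations (\ref{residue}) and (\ref{recursion});
\item[(C)] the blowup equations (\ref{blowup}), with no geometric assumptions;
\item[(D)] convergence of the instanton series for all values of the instanton
parameter, if $\e_1/\e_2\notin\mathbb R$.
\end{itemize}

\section{Topological Yang--Mills Correlators}
\label{setup}

I begin by fixing the notation and defining the integrals. Let $G$ be a simple,
simply connected complex group, with maximal torus $T_G$, roots $\Delta$,
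coroot lattice $Q$ and dual Coxeter number $h$. The invariant form is
normalized so that $d_\alpha=\frac12(\alpha^\vee,\alpha^\vee)$ equals $1$ for
long roots. Then $d_\alpha\in\{1,2,3\}$ and
\begin{equation}
\label{killing}
\sum_{\beta\in\Delta}\beta(\lambda)^2=2h\,(\lambda,\lambda).
\end{equation}
Each $\lambda\in Q$ is also a homomorphism $\C^*\to T_G$. Fix a faithful
representation $V$, and define $\iota$ by
$\operatorname{Tr}_V a^2=\iota\,(a,a)$. A $G$-bundle of winding number $k$ has
$c_2=\iota k$ in this representation.

Two surfaces will be needed. The first is $S=\PP^1\times\PP^1$, with
coordinates $(x,y)$. The second is its blowup $\widehat S$ at $(\infty,0)$. In
both, let $L=\{y=\infty\}$, let $L'$ be the (strict transform of the) line
$\{x=\infty\}$, and put $D=L\cup L'$. Then $S\setminus D=\C^2$, while
$\widehat S\setminus D$ is the blowup at the origin of the plane with
coordinates $(z_1,z_2)=(xy,y)$. Its exceptional curve $C$ is the strict
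transform of $\{y=0\}$.

Let $M$ and $\widehat M$ be the moduli spaces of torsion-free sheaves $F$ on
$S$ and $\widehat S$ which have $c_1=0$, are locally free near $D$, and carry a
framing $F|_D\cong\cO_D\otimes V$. A bundle which is trivial on a $(-1)$-curve
descends to the blowdown. So these are the usual spaces of framed sheaves on
$\PP^2$ and on its blowup, and I use the following facts from
\cite[\S\S2,3]{ny}.
\begin{itemize}
\item $M$ and $\widehat M$ are smooth, fine moduli spaces. The torus
$T=(\C^*)^2\times T_G$ acts on them by rotations and changes of framing, with
equivariant parameters $(\e_1,\e_2,a)$. The weights of $(x,y)$ are
$(\e_1,\e_2)$ on $S$ and $(\e_1-\e_2,\e_2)$ on $\widehat S$.
\item There is a projective equivariant map $\pi$ from $M$ to the affine ADHM
space $M_0$. It sends $F$ to the bundle $F^{\vee\vee}$ together with the cycle
of $F^{\vee\vee}/F$, which records the zero-size instantons. For each $c_2$,
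dilations contract $M_0$ to its only fixed point $o$.
\item There is a projective equivariant map $\widehat\pi:\widehat M\to M_0$. If
$\varpi$ is the blowdown to $\PP^2$, then $\widehat\pi(F)$ is $\pi(\varpi_*F)$
with the cycle of $R^1\varpi_*F$ added.
\end{itemize}

By an \emph{instanton} I mean a locally free $F$ whose structure group reduces
to $G$, compatibly with the framing.

The basic tool is a pair of canonical gauges. Suppose that $F$ is locally free
and trivial on a horizontal line $y=\mathrm{const}\neq0$, as it is on $L$. The
same then holds on nearby lines, and over their union there is a unique
trivialization $\tau:F\to\cO\otimes V$ which agrees with the framing on $L'$.
Likewise, along the vertical lines on which $F$ is locally free and trivial,
there is a unique trivialization $\sigma$ which agrees with the framing on $L$.
By cohomology and base change, both conditions are open and both
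trivializations exist in families. A reduction to $G$ is a section of a bundle
with affine fibre $GL(V)/G$, so it is constant along these lines. Hence the
reduction of an instanton is unique, and $\tau$ and $\sigma$ are
trivializations of the $G$-bundle.

Next, \emph{if $F$ is a limit of instantons, then $F^{\vee\vee}$ is an
instanton}. Indeed, take a family over a smooth curve with special member $F$
whose other members are instantons. Near $L$ the reduction is the constant one
in the gauge $\tau$, so it extends to the generic point of the special fibre.
A map to an affine variety extends across codimension two. The reduction
therefore extends to the whole locally free locus of the family, and from
there to $F^{\vee\vee}$.

For an instanton $E$, both $H^0(\ad E(-D))$ and $H^2(\ad E(-D))$ vanish. The
first group and the Serre dual of the second consist of sections of a bundle
which is $\cO(-1)^{\dim G}$ on a general horizontal line. So the instantons of
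winding number $k$ form a smooth variety, with tangent space $H^1(\ad E(-D))$
of dimension $2hk$. I call it $B_k$ on $S$ and $\widehat B_k$ on $\widehat S$.
It is immersed in $M$ or $\widehat M$, because $\operatorname{Lie}G$ is a
direct summand of $\operatorname{End}V$. By the previous paragraph it is a
closed submanifold of the locally free locus.

Let $X_k$ and $\widehat X_k$ be the closures of $B_k$ and $\widehat B_k$, and
put $U_k=\pi(X_k)$. These spaces may be singular, and nothing will be assumed
about their singularities.

I use equivariant Borel--Moore homology $H_*$ with complex coefficients. Only
the compact part of $T$ matters for it, so classes can be restricted to
analytic open sets invariant under that part. The localization theorem
\cite{ab,brion} says that, for a subtorus $T'\subset T$, the map
$H^T_*(Y^{T'})\to H^T_*(Y)$ becomes an isomorphism once the weights which are
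nonzero on $\operatorname{Lie}T'$ are inverted. When $Y^T$ is compact, this
defines integration over $Y$. The contribution of an open and closed part of
$Y^T$ depends only on a neighbourhood of it, and contributions multiply under
products.

Let $\cF$ be the universal sheaf. The operator
$\operatorname{Tr}_V\phi^n$ at the origin is represented by the class
$n!\operatorname{ch}_n(\cF)|_{\{0\}\times M}$. For a polynomial $\cA$ in these
operators, the $k$-instanton correlator is the rational function of
$(\e_1,\e_2,a)$ defined by
\begin{equation}
\label{def}
\pi_*\big(\cA\cap[X_k]\big)=\vev{\cA}_k\,[o],\qquad Z_k=\vev{1}_k .
\end{equation}
Its denominator is a product of weights of $T$. For $k=0$ it is the classical
value of $\cA$ at $\phi=a$. For $SU(N)$ with $V=\C^N$, this is Nekrasov's
definition.

\section{Zero-Size Instantons}

A framed sheaf can be cut along vertical lines on which it is trivial. This is
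the factorization of Braverman, Finkelberg and Gaitsgory \cite{bfg}. It cannot
separate a zero-size instanton from a background which is nontrivial on every
line through it, and all the backgrounds needed below are of this kind. The
remedy is to make a Hecke modification along $L$ before cutting, and to undo it
afterwards. The idea is akin to the use of zastava spaces as local models in
\cite{bfgm}.

Work on either surface, and fix $\lambda\in Q$. Given $F$, let $F^\lambda$ be
the sheaf which equals $F$ away from $L$, and is extended across $L$ by
declaring
\begin{equation}
\label{twist}
\tau'=\lambda(y)\,\tau
\end{equation}
to be a trivialization. It is \emph{$\lambda$-framed}, in the following sense.
It is locally free near $D$ and trivial on $L$, and it has a trivialization
$\varphi$ on $L'\setminus L$ such that $\lambda(y)\varphi$ extends to a
trivialization at $L\cap L'$.

Conversely, for any $\lambda$-framed sheaf, $\lambda(y)\varphi$ propagates
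along horizontal lines to a unique trivialization $\tau'$ near $L$. Declaring
$\lambda(y)^{-1}\tau'$ to be regular along $L$ produces an ordinary framed
sheaf. Thus $F\mapsto F^\lambda$ is a bijection from framed to
$\lambda$-framed sheaves. A $\lambda$-framed sheaf is trivialized on $L$ by
$\tau'$. So it has a canonical trivialization $\sigma'$ along the vertical
lines on which it is locally free and trivial.

Now define three open sets:
\begin{itemize}
\item $\Omega$ consists of the $F$ for which $F^\lambda$ is locally free and
trivial on each vertical line with $|x|=1$;
\item $\Omega^\out\subset\Omega$ consists of those for which this holds
whenever $|x|\le1$;
\item $\Omega^\inn\subset M$ consists of the framed sheaves on $S$ which are
themselves locally free and trivial on each vertical line with $|x|\geq1$.
\end{itemize}
For $F\in\Omega$, the trivialization $\sigma'$ exists over an annulus around
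$|x|=1$. Use it to glue the part of $F^\lambda$ inside the circle to the trivial
bundle on the rest of $S$. The result is a sheaf $F^\inn\in\Omega^\inn$. Use it
again to glue the part of $F^\lambda$ outside the circle to the trivial bundle
inside. The result is $\lambda$-framed, so it is $(F^\out)^\lambda$ for a unique
$F^\out\in\Omega^\out$.

The inverse construction glues the outer part of $(F^\out)^\lambda$ to the
inner part of $F^\inn$ by their canonical trivializations, and then undoes
(\ref{twist}). The glued sheaves are algebraic by GAGA. Every step works in
holomorphic families, so both constructions are holomorphic. They have the
following properties.

\begin{enumerate}
\item \emph{Chern classes add.} The modification (\ref{twist}) does not change
the Chern character, since $\operatorname{Tr}_V\lambda=0$ and $L\cdot L=0$.
Cutting and pasting is additive by excision. Hence $c_1(F^\out)=0$ and
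$c_2(F)=c_2(F^\out)+c_2(F^\inn)$.

\item \emph{$F$ is an instanton if and only if $F^\out$ and $F^\inn$ are.}
Indeed $\lambda(y)\in G$, and the canonical trivializations of a $G$-bundle
respect its reduction. This applies to both constructions. The same statement
follows for limits of instantons.

\item \emph{Nothing changes near the singular points.} Away from $L$, the
sheaf $F$ is identified with $F^\inn$ for $|x|<1$ and with $F^\out$ for
$|x|>1$, also in families. Both constructions commute with double duals.

\item \emph{The framing of $F^\inn$ transforms with a shift.} Let an element of
$T$ scale $y$ by $t_2$ and change the framing by $t\in T_G$. It multiplies
$\tau$ by $t$, and so multiplies $\tau'$ and $\sigma'$ by $t\,\lambda(t_2)$.
\end{enumerate}

This proves the following statement.

\medskip
\noindent\textbf{(A)} \emph{The map $\Phi(F)=(F^\out,F^\inn)$ is a
biholomorphism $\Omega\to\Omega^\out\times\Omega^\inn$. It restricts to}
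\begin{equation}
\label{fact}
X_k\cap\Omega\;\cong\;\bigsqcup_{j}\,(X_{k-j}\cap\Omega^\out)\times
(X_j\cap\Omega^\inn).
\end{equation}
\emph{On $\widehat S$ the same holds with $\widehat X_k$ and $\widehat X_{k-j}$
in place of $X_k$ and $X_{k-j}$. The map is equivariant for the compact torus,
which acts on $\Omega^\inn$ with the given weights of $x,y$ and with $a$
replaced by $a+\e_2\lambda$.}
\medskip

The case $\lambda=0$ recovers a known fact about the boundary \cite{bfg}. Let
$F\in X_k$ be singular at some point. After an affine change of coordinates,
$F\in\Omega$ and this is the only singular point with $|x|\le1$. The length of
$F^{\vee\vee}/F$ there is $c_2(F^\inn)-c_2((F^\inn)^{\vee\vee})$, and both
terms are multiples of $\iota$. Counting zero-size instantons in units of
$\iota$, I obtain
\begin{equation}
\label{strata}
U_k\subset\bigsqcup_{j=0}^{k}B_{k-j}\times\Sym^j\C^2 .
\end{equation}
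In particular $U_k\setminus B_k$ has codimension at least two. The
normalization of $U_k$ is then the spectrum of the ring of regular functions on
$B_k$. So $Z_k$ does not depend on $V$. It is the leading term of the Hilbert
series of $B_k$, which is the standard $k$-instanton partition function
\cite{ny,brav}.

\section{Recursion Relations}

Let $\chi$ be a nonzero weight of $T$, and let $T'$ be the identity component
of its kernel. By localization, $\vev{\cA}_k$ can have a pole along $\chi=0$
only if $T'$ fixes a point of $U_k$ other than $o$. I first find these points.

Suppose that $\chi$ does not involve $a$, so that $T'\supset T_G$. If an
instanton $E$ is fixed by $T_G$, a regular element of $\operatorname{Lie}T_G$
extends from $D$ to a section of $\ad E$. The invariant polynomials of this
section are constant, so it reduces $E$ to $T_G$. A framed $T_G$-bundle on $S$
is trivial. Hence
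\begin{equation}
\label{abelian}
U_k^{T_G}\subset\Sym^k\C^2 ,
\end{equation}
and $T'$ fixes only $o$ unless $\chi$ is proportional to $\e_1$ or $\e_2$.

Suppose now that $\chi$ involves $a$. Then $T'$ maps onto $(\C^*)^2$. A fixed
point consists of a fixed instanton $E$ and some zero-size instantons at the
origin. The lines on which $E$ is trivial form invariant open sets containing
$L$ and $L'$. So $\tau$ is defined for all $y\ne0$, and $\sigma$ for all
$x\neq0$. The transition function $g=\tau\sigma^{-1}$ is a $G$-valued
polynomial in $1/x$ and $1/y$. It determines $E$ away from the origin, and
therefore everywhere. Since $g=1$ on $D$,
\[
\log g=\sum_{i,j\geq1}g_{ij}\,x^{-i}y^{-j},\qquad
g_{ij}\in\operatorname{Lie}G .
\]
The component of $g_{ij}$ along the root vector $e_{-\alpha}$ has weight
$i\e_1+j\e_2-\alpha(a)$, and the Cartan component has weight $i\e_1+j\e_2$.
Only components whose weight is proportional to $\chi$ can be nonzero. Since
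$i,j>0$ and the root system is reduced, there is at most one. So $E$ is trivial
unless, up to a factor in $\chi$,
\begin{equation}
\label{fixed}
\chi=m\e_1+n\e_2-\alpha(a),\qquad
g=\exp\big(u\,x^{-m}y^{-n}e_{-\alpha}\big),
\end{equation}
with $\alpha\in\Delta$, $m,n\geq1$ and $u\in\C^*$. The parameter $u$ has weight
$\chi$.

Each such $g$ does come from an instanton $E_u$. Take $\lambda=-n\alpha^\vee$.
In the $SL_2$ subgroup of the root $\alpha$ one has
\begin{equation}
\label{matrix}
\begin{pmatrix}1&-u^{-1}x^my^{-n}\\0&1\end{pmatrix}
\underbrace{\begin{pmatrix}y^{-n}&0\\0&y^{n}\end{pmatrix}}_{\lambda(y)}
\underbrace{\begin{pmatrix}1&0\\ux^{-m}y^{-n}&1\end{pmatrix}}_{g}
=\begin{pmatrix}0&-u^{-1}x^m\\ux^{-m}&y^n\end{pmatrix}.
\end{equation}
Call the first matrix $g_-$ and the right-hand side $g_+$. The identity says
that $g_-\tau'=g_+\sigma$. The left side is a trivialization for
$x\neq\infty$, $y\neq0$, and the right side is one for $x\in\C^*$,
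$y\neq\infty$. Together they trivialize the modified bundle on
$\C\times\PP^1$ minus the origin. So the bundle extends across the origin to an
instanton $E_u$, and $E_u\in\Omega^\out$ for this $\lambda$.

By property 4, $T'$ acts on the fibre of $E_u$ at the origin through
\[
a'=a-n\e_2\alpha^\vee .
\]
To find the tangent weights at $E_u$, apply the holomorphic Lefschetz formula
to $\ad E_u(-D)$ and to $\operatorname{Lie}G\otimes\cO(-D)$. The second bundle
has no cohomology, and the two have equal weights at the fixed points on $D$.
Therefore
\[
\operatorname{ch}H^1(\ad E_u(-D))=\sum_{\beta\in\Delta}
\frac{e^{\beta(a)}-e^{\beta(a')}}{(1-e^{-\e_1})(1-e^{-\e_2})} .
\]
Put $\nu_\beta=\beta(\alpha^\vee)$. Roots with $\nu_\beta=0$ drop out. Pair each
$\beta$ having $\nu_\beta>0$ with its reflection $\beta-\nu_\beta\alpha$, and use
$\alpha(a)=m\e_1+n\e_2$. The character becomes
\begin{equation}
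\label{tangent}
\sum_{\beta:\ \nu_\beta>0}e^{\beta(a)}\,
\frac{1-e^{-\nu_\beta m\e_1}}{1-e^{-\e_1}}\;
\frac{1-e^{-\nu_\beta n\e_2}}{1-e^{-\e_2}} .
\end{equation}
By (\ref{killing}) there are $2h\,d_\alpha mn$ weights, so $E_u$ has winding
number $\ell=d_\alpha mn$. Exactly one weight vanishes on $T'$, namely the one
along the curve $u\mapsto E_u$. The product of the others is
\begin{equation}
\label{P}
P_{\alpha,m,n}(a)=\prod_{\beta:\ \nu_\beta>0}\ \
\sideset{}{'}\prod_{\substack{0\le i<\nu_\beta m\\ 0\le j<\nu_\beta n}}
\big(\beta(a)-i\e_1-j\e_2\big),
\end{equation}
where the prime omits the factor $(\beta,i,j)=(\alpha,m,n)$.

I can now compute the residue. If $k<\ell$, only $o$ is fixed and there is no
pole. Let $k=\ell+j$ with $j\geq0$. By (A), the points $(E_u,j\cdot0)$ lie in
$U_k$. Together with $o$, which is their limit as $u\to0$, they make up the
fixed set $Y=U_k^{T'}$. Thus $Y$ is homeomorphic to a line of weight $\chi$,
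its homology is freely generated by $[Y]$, and $[o]=\chi[Y]$. Localization gives
\begin{equation}
\label{f}
\pi_*\big(\cA\cap[X_k]\big)=f\,[Y],\qquad \vev{\cA}_k=f/\chi ,
\end{equation}
where $f$ has no pole along $\chi=0$. So the pole is at most simple.

To find $f$ on $\chi=0$, restrict (\ref{f}) to $T'$ and to a neighbourhood of
$(E_1,j\cdot0)$. Choose a ball $W\subset B_\ell\cap\Omega^\out$ around $E_1$ on
which the compact part of $T'$ acts linearly. Its fixed set is a disc $W'$ in
the curve $\{E_u\}$, and
\[
[W]=[W']/P_{\alpha,m,n}(a).
\]
By property 3, the open set $\Phi^{-1}\big(W\times(X_j\cap\Omega^\inn)\big)$ is
a union of fibres of $\pi|_{X_k}$, and $\Phi$ carries them to the fibres of
$\mathrm{id}\times\pi$. Both maps are proper. So a neighbourhood of
$(E_1,j\cdot0)$ in $U_k$ is equivariantly homeomorphic to
$W\times\pi(X_j\cap\Omega^\inn)$.

Again by property 3, the class $\cA$ is pulled back from the second factor. On
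this neighbourhood the left side of (\ref{f}) is therefore
\[
[W]\times\pi_*\big(\cA\cap[X_j]\big)
=\frac{\vev{\cA}_j(a')}{P_{\alpha,m,n}(a)}\;[W'\times o].
\]
This step is legitimate for $T'$, because $\alpha(a')=m\e_1-n\e_2$ is not one of
the hyperplanes (\ref{fixed}). The shifted action of $T'$ on $U_j$ thus fixes
only $o$. The right side of (\ref{f}) restricts to $f\,[W'\times o]$, and
$[W'\times o]$ is not a torsion class, by localization. Comparing the two gives
$f$ on $\chi=0$.

It remains to control large $a$. Let $\cA$ be homogeneous of degree $s$ in
$\phi$, so that the class (\ref{def}) has complex dimension $2hk-s$. Localize it
with respect to $T_G$. This writes it as $\sum_i f_i\,\eta_i$, where the
$\eta_i$ are $(\C^*)^2$-equivariant classes on $U_k^{T_G}$. By (\ref{abelian})
they have complex dimension at most $2k$, and their integrals do not depend on
$a$. Each $f_i$ is homogeneous of degree at most $s-2k(h-1)$, and every linear
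factor of its denominator involves $a$. Hence the degree of $\vev{\cA}_k$ in
$a$, numerator minus denominator, is at most $s-2k(h-1)$.

Suppose this number is negative, and take $\xi\in\operatorname{Lie}T_G$ with
$\alpha(\xi)\neq0$ for every root. For general $a$, the rational function
$t\mapsto\vev{\cA}_k(a+t\xi)$ has only simple poles and vanishes at infinity.
It is then the sum of its polar parts. Setting $t=0$, I arrive at the following
result.

\medskip
\noindent\textbf{(B)} \emph{Apart from $\e_1\e_2=0$, the correlator
$\vev{\cA}_k$ can have poles only on the hyperplanes $\alpha(a)=m\e_1+n\e_2$
with $\alpha\in\Delta$, $m,n\geq1$ and $d_\alpha mn\le k$. These poles are at
most simple, and on such a hyperplane}
\begin{equation}
\label{residue}
\big(m\e_1+n\e_2-\alpha(a)\big)\,\vev{\cA}_k(a)
=\frac{\vev{\cA}_{k-d_\alpha mn}(a-n\e_2\alpha^\vee)}{P_{\alpha,m,n}(a)} .
\end{equation}
\emph{If $\cA$ has degree $s<2k(h-1)$, then for every regular $\xi$}
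\begin{equation}
\label{recursion}
\vev{\cA}_k(a)=\sum_{\alpha\in\Delta}\
\sum_{\substack{m,n\geq1\\ d_\alpha mn\le k}}
\frac{\vev{\cA}_{k-d_\alpha mn}(a_*-n\e_2\alpha^\vee)}
{\big(m\e_1+n\e_2-\alpha(a)\big)\,P_{\alpha,m,n}(a_*)},\qquad
a_*=a+\frac{m\e_1+n\e_2-\alpha(a)}{\alpha(\xi)}\,\xi .
\end{equation}
\emph{In particular, (\ref{recursion}) determines every $Z_k$ from $Z_0=1$.}
\medskip

For $SU(N)$ and $\cA=1$, equations (\ref{P}) and (\ref{residue}) reduce to
equations (3.2) and (3.3) of \cite{sb}. For $SU(2)$ and $k=1$ one has
$P=\e_1\e_2(\e_1+\e_2)$, and (\ref{recursion}) gives the familiar
\[
Z_1=\frac{2}{\e_1\e_2\big((\e_1+\e_2)^2-\alpha(a)^2\big)} .
\]
The short roots bring in a feature absent for $SU(N)$. Their poles appear only
from winding number $2mn$ on, or $3mn$ for $G_2$.

\section{Blowup Equations}

Following \cite{ny}, I compute in two ways the integrals over $\widehat X_k$ of
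powers of the class
\[
\mu=\iota^{-1}\,c_2(\cF)/[C]\in H^2_T(\widehat M).
\]
The first computation is the dimension argument of \cite{ny}. The second needs
the structure of $\widehat X_k$ near its fixed points, which (A) provides.

For an instanton $E$ on $\widehat S$ one has $H^2(\ad E(-D-C))=0$. The argument
of Section~\ref{setup} applies, since $C$ misses the general horizontal line. So
every deformation of $E|_C$ is induced by one of $E$. A general deformation of a
$G$-bundle on $\PP^1$ is trivial, because $G$ is simply connected \cite{ram}.
Hence the pullbacks from $B_k$ are dense in $\widehat B_k$, and
$\widehat\pi:\widehat X_k\to U_k$ is proper and birational. This gives
$\int_{\widehat X_k}1=Z_k$.

Let $U_k^0\subset U_k$ be the closed set of points with a zero-size instanton at
the origin. By (\ref{strata}), its dimension is at most $2h(k-1)$. If
$\widehat\pi(F)\notin U^0_k$, then $\varpi_*F$ is locally free at the origin. The
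injection $\varpi^*\varpi_*F\to F$ has cokernel of finite length, since both
sheaves have $c_1=0$. It is then an isomorphism near $C$, because the first sheaf
is locally free there and the second is torsion-free. So $F$ is trivial on $C$,
and $\mu$ vanishes over $U_k\setminus U^0_k$.

It follows that for $r\geq1$ the class
$\widehat\pi_*(\mu^r\cap[\widehat X_k])$ comes from $U_k^0$. It has complex
dimension $2hk-r$, so it is zero when $r<2h$. Thus
\begin{equation}
\label{vanish}
\int_{\widehat X_k}\mu^r=\delta_{r,0}\,Z_k,\qquad 0\le r<2h .
\end{equation}

Now localize. If $F\in\widehat X_k$ is fixed by $T$, the instanton
$F^{\vee\vee}$ reduces to $T_G$, by the argument preceding (\ref{abelian}). The
line bundles trivial on $D$ are the powers of $\cO(C)$. So $F^{\vee\vee}$ is
$E_\lambda=\cO(\lambda C)$ for some $\lambda\in Q$, and it has winding number
$\frac12(\lambda,\lambda)$. The singularities of $F$ lie at the two fixed points
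of $C$. These are $p_2$, at $x=y=0$, and its image $p_1$ under
$z_1\leftrightarrow z_2$.

Let $K(\lambda,j_1,j_2)\subset\widehat M$ be the compact set of subsheaves of
$E_\lambda$ with colength $\iota j_1$ at $p_1$ and $\iota j_2$ at $p_2$. These
sets cut the fixed locus of $\widehat X_k$ into finitely many open and closed
parts. Let $I(\lambda,j_1,j_2)$ be the contribution of such a part to the
integral of $1$.

The modification (\ref{twist}) turns $E_\lambda$ into $\cO(\lambda(C-L))$, which
is trivial on every vertical line with $x\neq\infty$. Hence
$K(\lambda,j_1,j_2)\subset\Omega$, and $\Phi$ maps it onto
$K(\lambda,j_1,0)\times\pi^{-1}(o)$. By (A), only integers $j_2$ occur, and
\[
I(\lambda,j_1,j_2)=I(\lambda,j_1,0)\;Z_{j_2}(\e_1-\e_2,\e_2;a+\e_2\lambda).
\]
The exchange $z_1\leftrightarrow z_2$ acts on the blowup of $\PP^2$, and so on
$\widehat M$. It swaps $p_1$ with $p_2$ and $\e_1$ with $\e_2$. The same formula
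therefore gives
\[
I(\lambda,j_1,0)=I(\lambda,0,0)\;Z_{j_1}(\e_1,\e_2-\e_1;a+\e_1\lambda).
\]
Finally, $E_\lambda$ is a smooth point, with tangent space
$\bigoplus_\beta H^1(\cO(\beta(\lambda)C-D))\otimes e^{\beta(a)}$. The weights of
these line bundle cohomologies are computed in \cite[\S3]{ny}. They give
$I(\lambda,0,0)=1/l_\lambda(a)$, where
\begin{equation}
\label{l}
l_\lambda(a)=\prod_{\beta\in\Delta}\ \
\prod_{\substack{i,j\geq0\\ i+j<-\beta(\lambda)}}\big(\beta(a)-i\e_1-j\e_2\big)
\prod_{\substack{i,j\geq1\\ i+j\le\beta(\lambda)}}\big(\beta(a)+i\e_1+j\e_2\big).
\end{equation}

Over $K(\lambda,j_1,j_2)$ one has
$c_2(\cF)=c_2(E_\lambda)+\iota j_1[p_1]+\iota j_2[p_2]$, and
$c_2(E_\lambda)$ restricts at $p_i$ to
$-\frac\iota2(a+\e_i\lambda,a+\e_i\lambda)$. The tangent weights of $C$ at $p_1$
and $p_2$ are $\e_2-\e_1$ and $\e_1-\e_2$, and the normal weights are $\e_1$ and
$\e_2$. Integrating over $C$ shows that $\mu$ restricts to the scalar
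\[
\mu_{\lambda,j_1,j_2}=(\lambda,a)+\tfrac12(\lambda,\lambda)(\e_1+\e_2)
+j_1\e_1+j_2\e_2 .
\]
Comparison with (\ref{vanish}) completes the proof of the blowup equations.

\medskip
\noindent\textbf{(C)} \emph{For every simple $G$, every $k\geq0$ and
$0\le r<2h$,}
\begin{equation}
\label{blowup}
\sum_{\substack{\lambda\in Q,\ j_1,j_2\geq0\\
\frac12(\lambda,\lambda)+j_1+j_2=k}}
\frac{(\mu_{\lambda,j_1,j_2})^r}{l_\lambda(a)}\,
Z_{j_1}(\e_1,\e_2-\e_1;a+\e_1\lambda)\,
Z_{j_2}(\e_1-\e_2,\e_2;a+\e_2\lambda)
=\delta_{r,0}\,Z_k(\e_1,\e_2;a).
\end{equation}

\section{Convergence}

Let $\e_1/\e_2\notin\mathbb R$, so that $\Gamma=\Z\e_1+\Z\e_2$ is a lattice in
$\C$. The recursion (B) will give a radius of convergence which grows with the
length of the basis $(\e_1,\e_2)$ of $\Gamma$. The blowup equation will then
replace any basis by longer ones.

Take a regular $\xi\in Q$, so that each $\alpha(\xi)$ is a nonzero integer. Call
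$a$ \emph{generic} if
\[
\beta(a)\notin\Gamma,\qquad
\alpha(\xi)\beta(a)-\beta(\xi)\alpha(a)\notin\Gamma
\]
for all roots $\beta$ in the first condition, and all pairs $\beta\neq\pm\alpha$
in the second. This excludes a locally finite union of hyperplanes. For generic
$a$, put $A=a+\Gamma\otimes Q$. Let $A'$ be the set of points of $A+\C\xi$ at
which some root takes a value in $\Gamma$.

The function $\alpha(\xi)\beta-\beta(\xi)\alpha$ is constant modulo $\Gamma$ on
$A+\C\xi$. So if $b\in A'$ and $\alpha(b)\in\Gamma$, the values $\beta(b)$ with
$\beta\neq\pm\alpha$ stay at a distance from $\Gamma$ which is bounded below
independently of $b$. There is therefore a $\delta\in(0,1]$ such that every
nonzero number $\beta(b)-\gamma$, with $b\in A\cup A'$ and $\gamma\in\Gamma$, has
modulus at least $\delta$. This $\delta$ is locally uniform in generic $a$, and
it does not depend on the basis of $\Gamma$.

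Fix a basis $(\e_1,\e_2)$ and put $R=\max(|\e_1|,|\e_2|)$. Let $N_k$ be the
supremum of $|Z_k|$ over the points of $A\cup A'$ which lie on no hyperplane
$\alpha(b)=m\e_1+n\e_2$ with $m,n\geq1$. Apply (\ref{recursion}) at such a point
$b$. Each new argument $b_*-n\e_2\alpha^\vee$ is again such a point. Indeed, the
only roots with values in $\Gamma$ there are $\pm\alpha$, and the values are
$\pm(m\e_1-n\e_2)$.

With $\ell=d_\alpha mn$, the denominator in (\ref{recursion}) has $2h\ell$
factors, each of modulus at least $\delta$. Among them are the nonzero numbers
$i\e_1+j\e_2$ with $-m<i\le m$ and $-n<j\le n$. If $R=|\e_2|$, then for each $i$
at most one $j$ gives a modulus below $R/2$. The case $R=|\e_1|$ is symmetric.
So at least $2mn\geq2\ell/3$ factors have modulus at least $R/2$, and the
denominator has modulus at least $\kappa^{-\ell}$, where
$\kappa=\delta^{-2h}(2/R)^{2/3}$. There are at most $|\Delta|\ell\le|\Delta|^\ell$
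terms with a given $\ell$. Hence
$N_k\le\sum_{\ell=1}^k(|\Delta|\kappa)^\ell N_{k-\ell}$, and by induction
\begin{equation}
\label{bound}
N_k\le(2|\Delta|\kappa)^k .
\end{equation}
For $\rho>0$ put
\[
\mathcal N(\e_1,\e_2)=\sum_{k\geq0}\rho^k\sup_{b\in A}|Z_k(\e_1,\e_2;b)| .
\]
By (\ref{bound}), this is finite for every basis with $R$ large enough.

The set $A$ is invariant under the shifts in (\ref{blowup}). The case $r=0$ thus
gives
\begin{equation}
\label{iterate}
\mathcal N(\e_1,\e_2)\le\Theta\;\mathcal N(\e_1,\e_2-\e_1)\;
\mathcal N(\e_1-\e_2,\e_2),\qquad
\Theta=\sum_{\lambda\in Q}\frac{\rho^{(\lambda,\lambda)/2}}{\inf_{A}|l_\lambda|}.
\end{equation}
The sum $\Theta$ is finite for every $\rho$. To see this, note that the factors
of (\ref{l}) belonging to one root $\beta$ have the form $\beta(b)-\gamma$ with
distinct $\gamma\in\Gamma$. The $i$-th smallest has modulus at least $c\sqrt i$,
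where $c>0$ depends only on $\Gamma$ and $\delta$. There are
$h(\lambda,\lambda)$ factors in all, so
\[
|l_\lambda(b)|\geq c^{\,h(\lambda,\lambda)}
\sqrt{\big\lceil h(\lambda,\lambda)/|\Delta|\big\rceil!}\ .
\]

Now iterate (\ref{iterate}). Every basis which appears has the form
$(i\e_1-j\e_2,\,-i'\e_1+j'\e_2)$ with $i,j,i',j'\geq0$, and each step increases
$i+j+i'+j'$. After finitely many steps all the bases are long enough for
(\ref{bound}) to apply. So $\mathcal N(\e_1,\e_2)$ is finite for every $\rho$,
with a bound which is locally uniform in generic $a$.

Finally, let $a$ be any point off the polar hyperplanes. It is the centre of a
small complex disc which avoids them and whose boundary consists of generic
points. The maximum principle, applied to each $Z_k$, carries the bound from the
boundary to the centre, and likewise for nearby parallel discs. This proves the
last result.

\medskip
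\noindent\textbf{(D)} \emph{Let $G$ be simple and $\e_1/\e_2\notin\mathbb R$. The
series $\sum_k q^kZ_k(\e_1,\e_2;a)$ converges absolutely and locally uniformly
for all $q\in\C$ and all $a$ off the hyperplanes $\alpha(a)=m\e_1+n\e_2$,
$m,n\geq1$.}

\section{Conclusions}

I have shown that zero-size instantons relate correlators at different winding
numbers for every simple gauge group. Each pole in the Coulomb moduli comes from
a single family of $SL_2$ instantons. The remaining instantons shrink to the
origin, where they see the same theory with a shifted vacuum expectation value.
The same splitting proves the blowup equations, and the two recursions together
give convergence.

The cases $r=0,1,2$ of (\ref{blowup}) also determine every $Z_k$. So the
four-dimensional limit of the procedure used in \cite{ks} for the exceptional
groups is now established to all orders. Through \cite{bfn}, the results for
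$Z_k$ apply as well to the norms of Whittaker vectors of the $W$-algebras of
types $D$ and $E$.

The scope of these results is the pure four-dimensional theory. The
five-dimensional blowup equations would also need a vanishing theorem for
coherent cohomology, which I have not proved. I have not treated hypermultiplets
or a nonzero 't~Hooft flux through $C$. Convergence for real $\e_1/\e_2$ is not
covered either, although for unitary groups it is known for negative ratios and
generic $a$ \cite{lf}. Since (A) is an isomorphism of complex spaces, it is
available for the first two of these problems.

\begin{thebibliography}{99}

\bibitem{bftt} D.~Bellisai, F.~Fucito, A.~Tanzini and G.~Travaglini,
\emph{Instanton calculus, topological field theories and $N=2$ super Yang--Mills
theories}, JHEP 07 (2000) 017.

\bibitem{fucito} F.~Fucito, \emph{Multi-instanton calculus in supersymmetric
theories}, arXiv preprint, August 2000.

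\bibitem{nek} N.~Nekrasov, \emph{Seiberg--Witten prepotential from instanton
counting}, hep-th/0206161.

\bibitem{ny} H.~Nakajima and K.~Yoshioka, \emph{Instanton counting on blowup.~I},
Invent. Math. 162 (2005) 313, math/0306198.

\bibitem{zam} Al.~B.~Zamolodchikov, \emph{Conformal symmetry in two dimensions:
an explicit recurrence formula for the conformal partial wave amplitude},
Commun. Math. Phys. 96 (1984) 419.

\bibitem{pog} R.~Poghossian, \emph{Recursion relations in CFT and $N=2$ SYM
theory}, arXiv:0909.3412; \emph{Recurrence relations for the $W_3$ conformal
blocks and $N=2$ SYM partition functions}, arXiv:1705.00629.

\bibitem{fl} V.~Fateev and A.~Litvinov, \emph{On AGT conjecture},
arXiv:0912.0504.

\bibitem{sb} E.~Sysoeva and A.~Bykov, \emph{Recurrence relation for instanton
partition function in $SU(N)$ gauge theory}, arXiv:2209.14949.

\bibitem{lf} B.~Le~Floch, \emph{Convergence of Nekrasov instanton sum for unitary
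quivers}, arXiv:2606.31953.

\bibitem{bfg} A.~Braverman, M.~Finkelberg and D.~Gaitsgory, \emph{Uhlenbeck
spaces via affine Lie algebras}, math/0301176.

\bibitem{brav} A.~Braverman, \emph{Instanton counting via affine Lie algebras I},
math/0401409.

\bibitem{be} A.~Braverman and P.~Etingof, \emph{Instanton counting via affine Lie
algebras II}, math/0409441.

\bibitem{bfn} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Instanton moduli
spaces and $W$-algebras}, arXiv:1406.2381.

\bibitem{ks} C.~Keller and J.~Song, \emph{Counting exceptional instantons},
arXiv:1205.4722.

\bibitem{kklls} J.~Kim, S.-S.~Kim, K.-H.~Lee, K.~Lee and J.~Song,
\emph{Instantons from blow-up}, JHEP 11 (2019) 092.

\bibitem{ab} M.~Atiyah and R.~Bott, \emph{The moment map and equivariant
cohomology}, Topology 23 (1984) 1.

\bibitem{brion} M.~Brion, \emph{Poincar\'e duality and equivariant (co)homology},
Michigan Math. J. 48 (2000) 77.

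\bibitem{bfgm} A.~Braverman, M.~Finkelberg, D.~Gaitsgory and I.~Mirkovi\'c,
\emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. 8
(2002) 381.

\bibitem{ram} A.~Ramanathan, \emph{Deformations of principal bundles on the
projective line}, Invent. Math. 71 (1983) 165.

\end{thebibliography}

\end{document}
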